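\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\del}{\partial}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\muor}{\mu^{\mathrm{or}}}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newenvironment{cited}[1]{\par\medskip\noindent\textbf{#1}\ \itshape}{\par\medskip}

\title{Asymptotic Counts of Essential Surfaces\\via Volumes of Measured Laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
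We show that if an orientable finite-volume hyperbolic 3-manifold contains a closed essential surface, then the number of closed orientable essential surfaces with $\chi\ge -n$ is asymptotic to $c\,n^{\dim\ML_0}$ with $c>0$. No assumption on nonorientable surfaces is needed. The constant $c$ is a volume in $\ML_0$, as conjectured by Dunfield, Garoufalidis and Rubinstein. We prove the same for surfaces with boundary, and we show that the count of all essential surfaces, orientable or not, is a quasi-polynomial.
\end{abstract}

\tableofcontents

\section{Introduction}

Multicurves on a surface are the integral points of its measured lamination space. Their number grows with exponent equal to the dimension of that space, and the leading coefficient is a Thurston volume. Oertel \cite{O88} constructed a measured lamination space $\ML$ for a 3-manifold $M$, and one expects it to govern the number of essential surfaces in the same way. We write $\ML_0$ for the subspace of laminations that miss $\del M$. Surfaces are counted up to isotopy and may be disconnected.

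Suppose $M$ is compact, orientable, irreducible, $\del$-irreducible, atoroidal and acylindrical, and that it \emph{contains no closed nonorientable essential surface}. Dunfield, Garoufalidis and Rubinstein \cite{DGR} proved that the number of closed essential surfaces with $\chi=-2n$ is eventually a quasi-polynomial in $n$. So the number with $\chi\ge-2n$, if not identically zero, is asymptotic to $c\,n^d$. Ellefsen \cite{E} computed $\dim\ML$ and $\dim\ML_0$ from normal surface data, and deduced their conjecture that $d=\dim\ML_0$. That paper ends with three open problems. Two are to allow nonorientable surfaces and surfaces with boundary, and the third is the following.

\begin{cited}{Conjecture (\cite{DGR}, following Conjecture 1.12).}
The Lebesgue measures on the branched surface charts, normalized by the lattices of integral weights, fit together to give a measure on $\ML_0$. The constant $c$ is given by the volume of $\chi^{-1}([-1,0])$.
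\end{cited}

Outside the setting of \cite{DGR}, the general results we know of are upper bounds, such as those of Purcell--Tsvietkova \cite{PT} and Lackenby--Tsvietkova \cite{LT}. In this paper we solve all three problems and remove the italicized hypothesis. A \emph{chart} below is the cone of positive weights on one of Oertel's branched surfaces (see Section~\ref{sec:bg}).

\begin{thm}\label{thm:main}
Let $M$ be a compact connected orientable irreducible $\del$-irreducible atoroidal 3-manifold. Let $\F$ be the set of isotopy classes of closed essential surfaces, orientable or not, and let $X=\ML_0$. Alternatively, assume $M$ is also acylindrical, let $\F$ be the set of isotopy classes of all essential surfaces, and let $X=\ML$. Suppose $\F\ne\varnothing$, and put $d=\dim X$ and $P=\{\lambda\in X\mid\chi(\lambda)\ge-1\}$. Then:
\begin{enumerate}
\item The number of $F\in\F$ with $\chi(F)=-n$ agrees with a quasi-polynomial for all $n\ge1$.
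\item There is a measure $\mu$ on $X$, equal on each $d$-dimensional chart to a positive integer multiple of Lebesgue measure, such that $\mu(P)$ is a positive rational number and
\[\#\{F\in\F\mid\chi(F)\ge-n\}=\mu(P)\,n^d+O(n^{d-1}).\]
\item There is a measure $\muor$ on $X$ with $0<\muor(P)<\infty$ such that
\[\#\{F\in\F\mid F\text{ orientable},\ \chi(F)\ge-n\}=\muor(P)\,n^d+o(n^d).\]
On each $d$-dimensional chart it has density $2^{-r(\lambda)}$, where $r(\lambda)\in\{0,\dots,d\}$ is a mod $2$ rank determined by the one-sided loops in the leaves of $\lambda$ (Section~\ref{sec:systems}).
\item The laminations $F/n$ counted in (2) and (3), each given mass $n^{-d}$, converge weakly to $\mu|_P$ and $\muor|_P$ respectively. If every $F\in\F$ is orientable, then $\mu=\muor$, and this measure is Lebesgue measure on every $d$-dimensional chart.
\end{enumerate}
\end{thm}

The hypotheses hold for the compact core of every orientable finite-volume hyperbolic 3-manifold. The conditions on tori and annuli cannot be dropped, since parallel copies of a surface with $\chi=0$ make the counts infinite. The exponent $d$ is the dimension computed in \cite{E}. For closed orientable surfaces we get the following.

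\begin{corollary}
Let $M$ be a compact connected orientable irreducible $\del$-irreducible atoroidal 3-manifold containing a closed essential surface, and let $d=\dim\ML_0$. The number of closed orientable essential surfaces with $\chi\ge-2n$ is asymptotic to $\muor(P)\,(2n)^d$.
\end{corollary}

With part (4), this proves the conjecture in the form $c=2^d\vol(P)$. The factor $2^d$, which is not written in \cite{DGR}, appears because their count runs up to $-\chi=2n$.

Parts (1) and (2) come from combining the work of Oertel \cite{O84,O88} and Tollefson \cite{T}, through the linear maps used in \cite{E}, with a study of which surfaces are doubles. Part (3) needs a new idea. Each one-sided loop in a branched surface imposes a parity condition on some open cone of weights. There may be infinitely many such cones, and cones of small total volume could a priori contain most lattice points. We show that they do not: apart from a set of small density, a nonorientable carried surface contains a one-sided loop of bounded length (Theorem~\ref{thm:tight}). One dimension down, the role of one-sided leaves was found by Danthony and Nogueira \cite{DN}, and their effect on curve counting is studied in \cite{Gen,EGPS}.

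\section{Background and Conventions}\label{sec:bg}

Throughout, $M$ is compact, connected, orientable, irreducible and $\del$-irreducible, with a fixed finite triangulation. Surfaces are nonempty, compact and properly embedded. A surface is orientable iff it is two-sided. Isotopy is written $\sim$, and $2F$ denotes the frontier of a regular neighborhood of $F$. An orientable surface is \emph{essential} if it is incompressible and $\del$-incompressible and no component is a sphere, a disk, or $\del$-parallel. As in \cite{DGR}, an arbitrary surface $F$ is essential if $2F$ is.

\subsection{Least Weight Surfaces}

An \emph{lw-surface} is an orientable, incompressible, $\del$-incompressible normal surface that meets the 1-skeleton minimally within its isotopy class. A face of the projective normal solution space is an \emph{lw-face} if all orientable surfaces it carries are lw-surfaces. It is \emph{complete} if it also carries every lw-surface isotopic to one of these. Each complete face $C$ comes with a subset $\dep(C)\subseteq C$ and a rational linear subspace $W_C$. We only need the following properties, in which $\vec F$ is the vector of normal coordinates of $F$.

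\begin{cited}{Theorem A (Tollefson \cite{T}, in the form of \cite[Section 3]{DGR}).}
The interior of each lw-face lies in $\dep(C)$ for a unique complete face $C$. If $C$ and $C'$ are complete and the orientable surfaces $F$ and $G$ are carried by $\dep(C)$ and $\dep(C')$, then $F\sim G$ iff $C=C'$ and $\vec F-\vec G\in W_C$.
\end{cited}

\subsection{Branched Surfaces}

For a branched surface $B$, let $V$ be the space of real solutions of the branch equations, $\Lambda$ the lattice of integral solutions, and $Z$ the open cone of positive solutions. A nonzero, nonnegative $w\in\Lambda$ gives a surface $B(w)$, and $\chi(B(w))$ is linear in $w$. The fibered neighborhood $N=N(B)$ has horizontal boundary $\del_hN$ and vertical boundary $\del_vN$. Following \cite{FO}, $B$ is \emph{incompressible} if it has no disk or half-disk of contact, $\del_hN$ is incompressible and $\del$-incompressible in $M-N^\circ$, and $M-N^\circ$ contains no monogon.

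\begin{cited}{Theorem B (Oertel \cite[Theorem 4]{O84}, \cite[Theorem 4.1]{O88}).}
There are finitely many transversely recurrent incompressible branched surfaces $B_1,B_2,\dots$ in $M$ such that:
\begin{enumerate}
\item Every orientable essential surface is isotopic to some $B_i(w)$ with $w$ positive, and every surface carried by $B_i$ is essential.
\item If orientable surfaces $B_i(w)$ and $B_i(w')$ are isotopic, with $w$ positive and $w'$ nonnegative, then $w=w'$.
\item The surfaces carried by $B_i$ are normal. Their normal coordinates are given by an integral linear map $\rho_i$, which sends $Z_i$ into the cone over an lw-face.
\end{enumerate}
\end{cited}

Item (3) records that Oertel builds the $B_i$ from least weight surfaces. For this construction in a triangulation, see \cite[Section 3]{T} and \cite[Sections 2 and 8]{E}.

A point of $\ML$ is a positively weighted transversely recurrent incompressible branched surface, up to finitely many splittings, pinchings and isotopies. The Euler characteristic extends to $\ML$, being unchanged by these moves. Intersection numbers with closed curves give $\ML$ a metrizable topology, and the natural maps $\phi_i\colon Z_i\to\ML$ are embeddings \cite{O88}. These are our \emph{charts}. As in \cite{E}, $\dim\ML$ is the largest dimension of a chart. For $\ML_0$ one uses only those $B_i$ that miss $\del M$.

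\subsection{Lattice Points}

On a vector space with a lattice $\Lambda$, we normalize Lebesgue measure $\vol$ so that $\Lambda$ has covolume $1$. A set is \emph{polyhedral} if it is a finite disjoint union of relatively open rational polyhedral cones. Let $\chi$ be an integral linear form that is negative at every nonzero point in the closure of a polyhedral set. By Ehrhart's theorem \cite[Section 4.6]{S}, the number of lattice points of the set with $\chi=-n$ is a quasi-polynomial for $n\ge1$. The same holds for the points in a coset of $2\Lambda$ in $\Lambda$, since a nontrivial coset is the set difference of two lattices.

\section{Disjoint Cones}

We first remove the overlaps between charts. The set $\rho_i(Z_i)$ is convex and relatively open, so it lies in the cone over the interior of a single lw-face. Let $C_i$ be the complete face that Theorem A assigns to this face, and let $\theta_i$ be $\rho_i$ followed by the quotient by $W_{C_i}$. This is the map studied in \cite{E}. It is injective on $V_i$: otherwise its kernel would contain the difference of two distinct positive even weights, and Theorem A would contradict Theorem B(2). Define
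\[Z_i^*=Z_i-\bigcup_{j<i,\ C_j=C_i}\theta_i^{-1}\bigl(\theta_j(Z_j)\bigr).\]
This set is polyhedral.

\begin{lemma}\label{lem:pieces}
Every orientable essential surface is isotopic to $B_i(w)$ for exactly one pair $(i,w)$ with $w\in Z_i^*\cap\Lambda_i$.
\end{lemma}
\begin{proof}
Uniqueness follows from Theorem A and the injectivity of the $\theta_i$. For existence, write the surface as $G\sim B_j(w')$ with $w'$ positive. Take the least $i$ such that $C_i=C_j$ and $\theta_i(w)=\theta_j(w')$ for some $w\in Z_i$. Then $w$ is rational and lies in $Z_i^*$. Choose $k\ge1$ with $kw\in2\Lambda_i$. By Theorem A we have $B_i(kw)\sim B_j(kw')$, so $B_i(kw)$ consists of one packet of $k$ parallel surfaces for each component of $G$. Choosing one surface from each packet gives a surface $B_i(x)\sim G$ with $x$ integral and nonnegative. Then $B_i(kx)\sim B_i(kw)$, so $x=w$ by Theorem B(2).
\end{proof}

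\begin{lemma}\label{lem:disjoint}
The sets $\phi_i(Z_i^*)$ are pairwise disjoint.
\end{lemma}
\begin{proof}
Suppose $\phi_i(\lambda)=\phi_j(\lambda')$. A finite chain of splittings, pinchings and isotopies joining the two imposes rational linear equations on the weights involved. The given positive solution is a limit of positive rational solutions, and each of these gives isotopic orientable surfaces after scaling. By Theorem A and continuity, $C_i=C_j$ and $\theta_i(\lambda)=\theta_j(\lambda')$. For $\lambda\in Z_i^*$ and $\lambda'\in Z_j^*$ this forces $i=j$.
\end{proof}

\section{Halving Surfaces}

A nonorientable essential surface $F$ need not be carried by any $B_i$, but $2F$ always is. Fix $B=B_i$. For $g\in Z\cap\Lambda$, let $m(g)$ be the number of isotopy classes of surfaces $F$ with $2F\sim B(g)$. We will show that $m(g)$ depends only on the parity of $g$.

Suppose $G=B(g)$ is orientable. As in \cite{FO}, thicken $G$ to a product $T\subseteq N$ whose frontier contains $\del_hN$. We call the components of $M-T^\circ$ \emph{regions}. The horizontal boundary of a region is its intersection with $T$, and ``$I$-bundle'' will always mean an $I$-bundle whose $\del I$-subbundle is the horizontal boundary. Each region is a union of components of $M-N^\circ$ and components of the $I$-bundle $J=\overline{N-T}$, glued along $\del_vN$. Call a component $Q$ of $M-N^\circ$ \emph{fibered} if it is an $I$-bundle in which $Q\cap\del_vN$ is a union of fibers. This notion does not involve $g$. The next lemma is proved by the methods of \cite{FO,O84}.

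\begin{lemma}\label{lem:bundle}
A region is an $I$-bundle iff every component of $M-N^\circ$ in it is fibered.
\end{lemma}
\begin{proof}
Sufficiency follows by gluing the fibrations. For necessity, note that the components of $\del_vN$ are annuli and rectangles. A \emph{plug} is a fibered component $D^2\times I$ that meets exactly one of them. Let $J^+$ be the $I$-bundle formed by $J$ and the plugs, and let $\mathcal A$ be the set of components of $\del_vN$ that do not meet a plug.

We claim that no horizontal side of any $A\in\mathcal A$ cuts off a disk or half-disk $\Delta$ from the frontier of $T$. Otherwise take $\Delta$ innermost. If $\Delta$ lies in $J^+$, it gives a disk or half-disk of contact. If not, $\Delta$ is a component of $\del_hN$ in some component $Q$ of $M-N^\circ$ that is not a plug. Push $\Delta\cup A$ into $Q$. Since $\del_hN$ is incompressible and $\del$-incompressible, the other horizontal side of $A$ also cuts off a disk or half-disk in $\del_hN$. As $M$ is irreducible and $\del$-irreducible, $Q$ is then a plug. This proves the claim.

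Now suppose a region is an $I$-bundle. By the claim and the classification of annuli and rectangles in $I$-bundles \cite[Section 3]{W}, \cite[Section 5]{J}, each member of $\mathcal A$ in the region is either isotopic to a union of fibers or parallel into the horizontal boundary. In the second case, an innermost parallelism is a component of $M-N^\circ$ or of $J^+$. The former would contain a monogon. The latter is impossible, since a fiber of an $I$-bundle is not homotopic rel endpoints into the horizontal boundary. So all these members of $\mathcal A$ can be made vertical, and the pieces they cut off are fibered.
\end{proof}

\begin{lemma}\label{lem:half}
The number $m(g)$ lies in $\{0,1,2\}$ and depends only on the class of $g$ in $\Lambda/2\Lambda$.
\end{lemma}
\begin{proof}
The class of $B(g)$ in $H_2(M,\del M;\Z/2)$ depends only on $g$ mod $2$. If it is nonzero then $m(g)=0$. If it is zero, then $B(g)$ is two-sided, and there are exactly two ways to color the regions black and white so that the color changes across $B(g)$. The two induced colorings of the components of $M-N^\circ$ depend only on $g$ mod $2$.

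Call a coloring \emph{good} if all black regions are $I$-bundles. The zero sections of these bundles are well defined up to isotopy and form a surface $F$ with $2F\sim B(g)$. Every such $F$ arises in this way. By Lemma~\ref{lem:bundle}, the number of good colorings depends only on $g$ mod $2$. If it is at most one, it equals $m(g)$.

If both colorings are good, then every component of $M-N^\circ$ is fibered and the fibers of $N$ extend to a one-dimensional foliation of $M$, independent of $g$. If this foliation is orientable, $M$ is a surface bundle over the circle. Both surfaces $F$ then consist of the same number of fibers, so $m(g)=1$. Otherwise some region is a twisted $I$-bundle. A one-sided loop in its zero section has odd intersection number with one of the two surfaces and misses the other, so $m(g)=2$.
\end{proof}

We write $\kappa_i$ for the sum of $m$ over $\Lambda_i/2\Lambda_i$. Since $B_i(2w)=2B_i(w)$, we have $\kappa_i\ge1$.

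\section{Interval Systems}\label{sec:systems}

It remains to find how often $B(w)$ is orientable. We translate this into a question about isometries between intervals, as was done for counting components by Agol, Hass and Thurston \cite{AHT} and, with parameters, by Lee \cite{L}. Our notation is that of word equations, as in Makanin's algorithm.

\begin{definition}[system]
A \emph{system} is a finite set of \emph{letters} and a finite list of \emph{relations} $u_j=v_j$. Here $u_j$ and $v_j$ are nonempty words, not necessarily reduced, in the letters and their inverses.
\end{definition}

A real function $\lambda$ on the letters gives each word a length $|u|_\lambda$, where $a$ and $a^{-1}$ both have length $\lambda(a)$. Put $|\lambda|=\sum_a\lambda(a)$. Let $V$ be the space of all $\lambda$ with $|u_j|_\lambda=|v_j|_\lambda$ for every $j$. Let $\Lambda$ be its lattice of integral points, and $Z$ its cone of positive points, which we assume is nonempty. Through Section~\ref{sec:reduction}, $d$ denotes $\dim V$. We put $\Lambda^*=\Hom(\Lambda,\Z)$, and call $\lambda$ \emph{generic} if no nonzero element of $\Lambda^*$ vanishes on it.

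For $\lambda\in Z$, regard the letter $a$ as the open interval $(0,\lambda(a))$, and let $D$ be the disjoint union of these intervals. Lay out each of $u_j$ and $v_j$ along the interval $(0,|u_j|_\lambda)$, reversing inverted letters. Points of this interval are \emph{positions}. A \emph{break} is a position at which two consecutive letters of $u_j$ or of $v_j$ meet, and the breaks divide the interval into open \emph{bands}. A position in a band matches two points of $D$, and we regard it as an edge between them. This defines a graph $\Gamma(\lambda)$ with vertex set $D$.

A point of $D$ is \emph{opposite a break} if some occurrence of its letter places it at a break. Let $\Sigma=\Sigma(\lambda)$ be the set of vertices in the components of $\Gamma(\lambda)$ that contain such a point. A position is \emph{singular} if it is a break or an edge between points of $\Sigma$.

The \emph{itinerary} $\gamma$ of a path in $\Gamma(\lambda)$ lists the pairs of letter occurrences used by its edges. It determines the endpoint of the path from the starting point by a formula $x\mapsto\pm x+f_\gamma(\lambda)$, with $f_\gamma\in\Lambda^*$. A closed path is \emph{one-sided} if the sign is negative, and \emph{two-sided} otherwise. A one-sided closed path must start at $f_\gamma(\lambda)/2$. Hence the set of $\lambda$ at which its itinerary is realized by a closed path is an open rational polyhedral cone. In particular, one-sided closed paths persist under small changes of $\lambda$.

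\begin{definition}[rank]
The \emph{rank} $r(\lambda)$ is the dimension of the subspace of $\Lambda^*/2\Lambda^*$ spanned by the forms $f_\gamma$ of the one-sided closed paths in $\Gamma(\lambda)$.
\end{definition}

For $w\in Z\cap\Lambda$, let $\Gamma^\circ(w)$ be the finite subgraph of $\Gamma(w)$ on the points with coordinate in $\frac12+\Z$. A one-sided closed path lies in $\Gamma^\circ(w)$ iff $f_\gamma(w)$ is odd. Let $\ell(w)$ be the least length of a one-sided closed path in $\Gamma^\circ(w)$, with $\ell(w)=0$ if there is none.

A branched surface $B$ gives a system with the same $V$, $\Lambda$ and $Z$. Triangulate $B$ so that the branch locus is a subcomplex, and take one letter for each triangle, with a chosen transverse orientation. At each edge not in $\del M$, the triangles on the two sides, read along the $I$-fiber, spell a relation. Then $\Gamma^\circ(w)$ is the dual graph of the induced triangulation of $B(w)$, and the sign of a path records its effect on the transverse orientation. Thus
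\begin{equation}\label{eq:orient}
B(w)\text{ is orientable}\iff\ell(w)=0.
\end{equation}

We say a system is \emph{tight on} an open cone $O\subseteq Z$ if
\[\lim_{L\to\infty}\ \limsup_{n\to\infty}\ n^{-d}\,\#\{w\in O\cap\Lambda\mid |w|\le n,\ \ell(w)>L\}=0.\]

\begin{thm}\label{thm:tight}
Every system is tight on $Z$.
\end{thm}

The proof occupies the next two sections. We first record the consequence we need.

\begin{corollary}\label{cor:density}
Let $A\subseteq Z$ be a bounded set whose boundary has measure zero, and let $f$ be bounded and continuous on $Z$. Then
\[\lim_{n\to\infty}n^{-d}\sum_{w\in nA\cap\Lambda,\ \ell(w)=0}f(w/n)=\int_Af(\lambda)\,2^{-r(\lambda)}\,d\lambda.\]
\end{corollary}
\begin{proof}
Define $r_L$ like $r$, using only paths of length at most $L$. Let $S_L$ be the set of $w\in Z\cap\Lambda$ with $\ell(w)=0$ or $\ell(w)>L$. Finitely many hyperplanes divide $Z$ into open cones, on each of which the same itineraries of length at most $L$ are realized by one-sided closed paths. On such a cone, $S_L$ is defined by requiring the corresponding forms to be even, so it agrees with a sublattice of index $2^{r_L}$. The formula therefore holds with $S_L$ and $r_L$ in place of $\{\ell=0\}$ and $r$. Now let $L\to\infty$, using Theorem~\ref{thm:tight} on the left and dominated convergence on the right.
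\end{proof}

\section{Balanced Systems}

Call a system \emph{balanced} if the linear form
\[E(\lambda)=\sum_j|u_j|_\lambda-|\lambda|\]
vanishes on $V$. In this section we prove that balanced systems are tight. The plan is to attach to each lattice point a box of definite volume, so that the boxes are disjoint and one-sided cycles persist throughout each box. This bounds a count by a volume.

Fix a balanced system, and let $h$ be the number of letters minus the number of relations. Let $w\in Z\cap\Lambda$. The set $\Sigma(w)$ consists of integer points, so it divides the letters into finitely many \emph{blocks} of integer length. The singular positions divide the relations into \emph{tiles}, and each tile matches a block in $u_j$ with a block in $v_j$. We use two finite graphs.
\begin{itemize}
\item The graph $G$ has the blocks as vertices and the tiles as edges.
\item The graph $Y$ has vertex set $\Sigma(w)\cup\{*\}$, where $*$ stands for all ends of letters. Its edges are the singular positions, each joining the two points that lie at that position. It is connected by the definition of $\Sigma$.
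\end{itemize}

\begin{lemma}\label{lem:euler}
Each component of $G$ contains exactly one simple cycle, and $Y$ has first Betti number $h$.
\end{lemma}
\begin{proof}
For a component $K$ of $G$, let $w_K(a)$ be the number of blocks of $K$ in the letter $a$. Both $|u_j|_{w_K}$ and $|v_j|_{w_K}$ equal the number of tiles of $K$ in the $j$th relation. So $w_K\in V$, and $E(w_K)=0$ says that $K$ has as many edges as vertices. In particular there are as many tiles as blocks. Now $Y$ has $\#\text{tiles}-\#\text{relations}$ edges and $\#\text{blocks}-\#\text{letters}+1$ vertices, which gives the second statement.
\end{proof}

Let $\xi$ be a real function on the blocks, thought of as a change in their lengths. Let $\delta_\xi(a)$ be the sum of $\xi$ over the blocks in $a$. We call $\xi$ a \emph{perturbation} if $\delta_\xi\in V$. Its \emph{slip} $s(p)$ at a singular position $p$ of the $j$th relation is the sum of $\xi$ over the blocks of $u_j$ before $p$, minus the corresponding sum for $v_j$. We set $s=0$ at the two ends of each relation. For a tile running from $p$ to $p'$ that matches $\beta$ in $u_j$ with $\beta'$ in $v_j$, we have
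\begin{equation}\label{eq:slip}
\xi(\beta)-\xi(\beta')=s(p')-s(p).
\end{equation}
Conversely, if $s$ vanishes at the ends of the relations and \eqref{eq:slip} holds for all tiles, then $\xi$ is a perturbation with slips $s$. Define
\[\|\xi\|=\max_\beta|\xi(\beta)|+\sum_p|s(p)|,\qquad R_w=\bigl\{w+\delta_\xi\bigm|\|\xi\|\le\tfrac1{10}\bigr\}.\]
Since blocks have length at least $1$, we have $R_w\subseteq Z$, and $|\lambda|\le2|w|$ on $R_w$.

\begin{lemma}\label{lem:volume}
There is $c>0$, depending only on the system, such that $\vol(R_w)\ge c$ for all $w\in Z\cap\Lambda$.
\end{lemma}
\begin{proof}
Every element of $V$ is $\delta_\xi$ for some perturbation $\xi$. Sliding a point $x\in\Sigma(w)$ by $t$ adds $t$ to $\xi$ on one adjacent block and $-t$ on the other. This leaves $\delta_\xi$ unchanged. It changes only the slips of the edges of $Y$ at $x$, and it changes the slip of each non-loop edge there by $\pm t$. Choose a spanning tree of $Y$. Working outward from $*$, we can make all slips on the tree vanish. Thus $V$ is the image of the space $\Phi$ of perturbations with no slip on the tree.

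By Lemma~\ref{lem:euler}, there are $h$ remaining slips. Given their values, the equations \eqref{eq:slip} can be solved for $\xi$ iff the signed sum of the right sides vanishes around each simple cycle of $G$. Each position borders two tiles, so these conditions are linear equations in $h$ unknowns with coefficients in $\{0,\pm1,\pm2\}$. There are only finitely many sets of such equations. Hence there is $C\ge1$, depending only on $h$, such that the solution space is spanned by integral vectors $s$ with $\sum|s(p)|\le C$.

For each of these vectors, solve \eqref{eq:slip} with $\xi=0$ on one block in each component of $G$. The solution is integral, and summing along simple paths in $G$ gives $|\xi|\le2C$. These solutions, together with the indicator functions of the components of $G$, span $\Phi$. So there are integral perturbations $\xi_1,\dots,\xi_d$ of norm at most $3C$ whose images $\delta_{\xi_i}\in\Lambda$ are linearly independent. Then $R_w$ contains all points $w+\sum t_i\delta_{\xi_i}$ with $0\le t_i\le1/(30dC)$, and we may take $c=(30dC)^{-d}$.
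\end{proof}

\begin{lemma}\label{lem:boxes}
The sets $R_w$ are pairwise disjoint.
\end{lemma}
\begin{proof}
Suppose $\lambda=w+\delta_\xi=w'+\delta_{\xi'}$, where $\xi$ and $\xi'$ have norm at most $\frac1{10}$ and slips $s$ and $s'$. Call the points of $\Sigma(w)$ and the ends of letters the \emph{marks} of $w$. Resizing the blocks by $\xi$ places each mark $x$ at a point $\psi(x)$ of the corresponding closed letter of $\lambda$. Distinct marks in one letter land at least $\frac9{10}$ apart. When a relation is laid out using $\lambda$, the two marks at a singular position $p$ land $|s(p)|$ apart. Define $\psi'$ in the same way for $w'$.

Let $*=x_0,x_1,\dots,x_k$ be a simple path in $Y$, with edges $p_1,\dots,p_k$. We construct a simple path $*=x_0',x_1',\dots,x_k'$ in the graph $Y'$ of $w'$, with edges $p_i'$, such that for $i\ge1$ the point $x_i'$ lies in the same letter as $x_i$ and
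\begin{equation}\label{eq:shadow}
|\psi(x_i)-\psi'(x_i')|\le\sum_{l\le i}\bigl(|s(p_l)|+|s'(p_l')|\bigr)\le\tfrac2{10}.
\end{equation}
The position $p_1$ is a break between two letter occurrences, and we let $p_1'$ be the break between the same two occurrences. For $i\ge1$, the position $p_{i+1}$ is the location of $x_i$ in some occurrence of its letter, and we let $p_{i+1}'$ be the location of $x_i'$ in that occurrence. In both cases let $x_{i+1}'$ be the mark on the other side of the relation.

In the layout given by $\lambda$, the distance between $\psi(x_{i+1})$ and $\psi'(x'_{i+1})$ is at most the sum in \eqref{eq:shadow} for $i+1$. This sum is at most $\frac3{10}$, since only $p'_{i+1}$ could be a repeated edge. But $\psi(x_{i+1})$ is at least $\frac9{10}$ from the ends of its letter and from any earlier $\psi(x_l)$ in that letter. So $x'_{i+1}$ is an interior point of the same letter, and it differs from all earlier $x_l'$. The new path is therefore simple, its edges are distinct, and the sum is at most $\frac2{10}$. This completes the induction.

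Since $Y$ is connected, every mark of $w$ lands within $\frac2{10}$ of a mark of $w'$, and the converse holds by symmetry. This gives an order-preserving bijection between the marks in each letter. Corresponding blocks have resized lengths differing by at most $\frac4{10}$, and so original lengths differing by at most $\frac6{10}$. These lengths are integers, so $w=w'$.
\end{proof}

Let $O_L$ be the open cone of those $\lambda\in Z$ for which $\Gamma(\lambda)$ has a one-sided simple cycle of length greater than $L$.

\begin{lemma}\label{lem:persist}
If $\ell(w)>L$ then $R_w\subseteq O_L$. Moreover $\bigcap_LO_L=\varnothing$.
\end{lemma}
\begin{proof}
A one-sided simple cycle of $\Gamma(w)$ that misses $\Sigma(w)$ acts as a reflection on each block it visits. So it visits only midpoints of blocks, and it is a simple cycle of $G$.

If $\ell(w)>L$, a shortest one-sided closed path in $\Gamma^\circ(w)$ is such a cycle. Let $\lambda=w+\delta_\xi\in R_w$. At a tile from $p$ to $p'$, the midpoints of the two resized blocks are offset by $\frac12(s(p)+s(p'))$. Along the cycle, the absolute values of these offsets sum to at most $\frac1{10}$. So the reflection given by the same itinerary at $\lambda$ has its fixed point within $\frac1{20}$ of the first midpoint, and the path from this point stays within $\frac3{20}$ of the successive midpoints. Its vertices thus lie in distinct resized blocks, and $\lambda\in O_L$.

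For the second statement, we bound the number of one-sided simple cycles. First, $G$ has at most $d$ components. Indeed, suppose $\xi$ is constant on each component and $\delta_\xi=0$. All slips vanish and the letters keep their lengths, so adjacent vertices of $Y$ are displaced by the same amount up to sign. As $*$ is not displaced, no mark is, and $\xi=0$. So the vectors $w_K$ are linearly independent.

It follows that $\Gamma(w)$ has at most $d$ one-sided simple cycles missing $\Sigma(w)$. The others are simple cycles of $Y$, so there are at most $2^h$ of them. By scaling, the bound $d+2^h$ holds at every rational point of $Z$. It then holds at every point, since finitely many distinct one-sided simple cycles persist, and remain simple and distinct, at nearby rational points. So no $\lambda$ lies in every $O_L$.
\end{proof}

\begin{corollary}\label{cor:balanced}
A balanced system is tight on $Z$.
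\end{corollary}
\begin{proof}
By the last three lemmas,
\[c\cdot\#\{w\mid|w|\le n,\ \ell(w)>L\}\le(2n)^d\vol\{\lambda\in O_L\mid|\lambda|\le1\}.\]
The volume on the right tends to $0$ as $L\to\infty$, because the $O_L$ decrease to the empty set.
\end{proof}

\section{Reduction to Balanced Systems}\label{sec:reduction}

Say a system is \emph{tight at} $\lambda$ if it is tight on some open cone containing $\lambda$. To prove Theorem~\ref{thm:tight}, it suffices to prove tightness at every generic $\lambda\in Z$. Indeed, generic points have full measure, so finitely many of the resulting cones cover all of $\{\lambda\in\overline Z\mid|\lambda|\le1\}$ except a compact set $A$ of arbitrarily small volume. For compact $A$ we have $\limsup n^{-d}\#(nA\cap\Lambda)\le\vol(A)$.

So fix a generic $\lambda$. We will simplify the system in the manner of the Rips machine \cite{BF,GLP}, while keeping track of the lattice. Call a relation \emph{short} if each of its words is a single letter or inverse letter. We use four moves.
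\begin{itemize}
\item \emph{Cut.} Split a relation into two at a break. If the break is opposite a point of a letter $a$, first divide $a$ at that point, substituting $a'a''$ for $a$ everywhere.
\item \emph{Delete.} Remove a short relation whose isometry is also given by a chain, possibly empty, of other short relations.
\item \emph{Merge.} Remove a short relation $a=b^{\pm1}$ with $a\ne b$, and substitute $b^{\pm1}$ for $a$.
\item \emph{Fold.} Remove a short relation $a=a^{-1}$, and substitute $bb^{-1}$ for $a$, where $b$ is a new letter of half the length.
\end{itemize}
By following a path from a break, we can cut at any given singular position using finitely many cuts.

\begin{lemma}\label{lem:moves}
Each move takes $\lambda$ to a generic point of the new system. If the new system is tight at that point, then the old one is tight at $\lambda$.
\end{lemma}
\begin{proof}
We use primes for the new system. The substitution defines a linear map $V'\to V$ taking $Z'$ into $Z$. For the first three moves it is an isomorphism taking $\Lambda'$ onto $\Lambda$. This is clear for Delete and Merge. If Cut divides a letter, the new equation expresses one of $a',a''$ as an integral form in the old letters. If it does not, the new equation holds at $\lambda$, and so on all of $V$ by genericity. For Fold, the map is an isomorphism taking $\Lambda'$ onto the sublattice where $w(a)$ is even, and the other lattice points of $Z$ have $\ell(w)=1$.

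Suppose $w'\in Z'\cap\Lambda'$ maps to $w$. Cut does not change $\Gamma^\circ$. Delete removes edges that can be replaced by paths of the same sign. Merge and Fold collapse disjoint pairs of adjacent vertices, compatibly with signs. In each case $\Gamma^\circ(w)$ has a one-sided closed path iff $\Gamma^\circ(w')$ does, and $\ell(w)\le2\ell(w')$. The lemma follows.
\end{proof}

The bands form a finite system of partial isometries of $D$, so the following theorem applies.

\begin{cited}{Theorem C (Imanishi; see \cite[Theorem 3.1]{GLP}).}
Let $\Sigma_0$ be the union of the finite components of $\Gamma(\lambda)$ in $\Sigma$. Then $D-\Sigma_0$ is a finite disjoint union of open sets, each a union of components. In each of these sets, either every component is finite or every component is dense.
\end{cited}

The set $\Sigma_0$ is finite. Cut at every position occupied by one of its points, and at every position that is a break of both words. The system then becomes a disjoint union of systems, one for each open set in Theorem C. For a disjoint union, $\Lambda$ is the product of the lattices, and $\ell$ is at most the maximum of its values on the factors. So we may treat the factors separately. A factor with finite components has no breaks, so all its relations are short and $\ell$ is at most the number of letters.

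We may therefore assume that \emph{every component of $\Gamma(\lambda)$ is dense in $D$}. Some point is then opposite a break, so $\Sigma$ is dense too. For $\eta>0$, let $\Gamma_\eta$ be the subgraph of $\Gamma(\lambda)$ whose edges are at distance at least $\eta$ from the ends of their bands. There are two cases. The first is the homogeneous case of \cite{GLP}.

\begin{lemma}\label{lem:axial}
If some $\Gamma_\eta$ has an infinite component, then $\ell$ is bounded on an open cone containing $\lambda$.
\end{lemma}
\begin{proof}
Since $\lambda$ is generic, we may identify each form in $\Lambda^*$ with its value at $\lambda$. Fix a point of the infinite component. By the pigeonhole principle, it is joined in $\Gamma_\eta$ to a convergent sequence of distinct points $x_k$ in one letter, by paths that have the same sign and whose forms agree mod $2\Lambda^*$. Each of these paths can be shifted by any amount less than $\eta$. Put $t_k=x_{k+1}-x_k$, so that $t_k\in2\Lambda^*$ is nonzero and $t_k\to0$. For all large $k$, the translations by $\pm t_k$ are realized by paths at every point of a fixed interval about $\lim x_k$.

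Every point of $D$ is joined to this interval by a path, so by conjugation the same holds near every point of $D$. By compactness we obtain:
\begin{quote}
$(\star)$ Given a compact subinterval of a letter, for all large $k$ any two of its points that differ by a multiple of $t_k$ are joined by a path realizing that translation.
\end{quote}

By genericity there is an open cone $O$ about $\lambda$ on which the same pairs of letter occurrences overlap. Let $\gamma$ be the itinerary of a one-sided closed path at any point of $O$. Each step of $\gamma$ is a band at $\lambda$. Before each step, we can use $(\star)$ to move into that band. This gives a path in $\Gamma(\lambda)$ that starts at some point $x$ and ends in the same letter, with formula $y\mapsto f-y$ for some $f\equiv f_\gamma$ mod $2\Lambda^*$. The path can be shifted to start at any $y$ near $x$. For large $k$, choose a multiple $t$ of $t_k$ such that $y=(f+t)/2$ is this close to $x$. Following the shifted path and then translating by $t$ gives a one-sided \emph{closed} path in $\Gamma(\lambda)$, with form $f+t\equiv f_\gamma$.

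Choose one such closed path for each class in the finite group $\Lambda^*/2\Lambda^*$ that arises in this way. They all persist on a smaller open cone $O'$ about $\lambda$. If $w\in O'\cap\Lambda$ has $\ell(w)>0$, then some $f_\gamma(w)$ is odd. So one of the chosen paths lies in $\Gamma^\circ(w)$, and this bounds $\ell(w)$.
\end{proof}

The second case is a version of Gaboriau's theorem on independent generators \cite{Gab}. We give a direct proof, since we need the simplification to be made by the four moves.

\begin{lemma}\label{lem:trees}
If every component of every $\Gamma_\eta$ is finite, then finitely many moves lead to a balanced system.
\end{lemma}
\begin{proof}
\emph{Step 1: choosing redundant strips.} A \emph{germ} of an open interval is a point of its closure together with a direction pointing into the interval. Let $\widetilde\Gamma$ be the graph whose vertices are the germs of letters and whose edges are the germs of bands. Each band has two \emph{end edges}. Choose a maximal set $I$ of end edges whose removal disconnects no component of $\widetilde\Gamma$. For each $e\in I$, choose a path in $\widetilde\Gamma-I$ joining the endpoints of $e$. These paths and $I$ form a finite graph $K$.

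Thicken each germ in $K$ to a small open interval in its direction, which we call a \emph{strip}. Use a common width on each component of $K$. We take the widths so small that the strips are disjoint and lie in the letters and bands. Since $\Sigma$ is dense, we can arrange that the far ends of the strips are singular. Each component of $K$ contains an end edge, so the near end of each strip in a band is singular or is an end of a relation.

Let $\Gamma'$ be $\Gamma(\lambda)$ with the edges in the strips of $I$ removed. It has the same components as $\Gamma(\lambda)$, since each removed edge is bypassed in the other strips. Choose $\eta>0$ less than the width of every strip and less than half the length of every band.

\emph{Step 2: every two-sided simple cycle of $\Gamma'$ lies in $\Gamma_\eta$.} Suppose not. Let $\delta<\eta$ be the least distance from an edge of the cycle to an end of its band, attained at the end $e$. No edge of $\Gamma'$ is within $\eta$ of an end of its band that belongs to $I$, so $e\notin I$. Since the cycle is two-sided, we can give its vertices and edges coherent directions, with the extremal edge pointing away from $e$. Shift everything by $\delta$ against these directions. The result is a closed path in $\widetilde\Gamma-I$ that passes through $e$ and repeats no edge. So $e$ can be added to $I$, contradicting maximality.

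\emph{Step 3: making the moves.} In each band choose a compact \emph{middle interval} with singular ends that contains all positions at distance at least $\eta$ from the ends of the band. The middle intervals lie in some $\Gamma_{\eta'}$, so they span a graph with finite components.

Cut at the ends of all middle intervals and of all strips in bands. If a letter has now been divided at a point inside a strip, cut all band strips of the same component of $K$ at the corresponding point. As the strips are disjoint, this takes finitely many cuts. Afterwards the strips of each component of $K$ are subdivided identically, and those in bands consist of short relations. Delete the relations in the strips of $I$. Apart from finitely many vertices and edges, the graph is now $\Gamma'$.

Let $\mathcal M$ be the set of remaining relations that lie in middle intervals. Cut at the breaks of these relations, and at all their positions that are joined to such a break by a path in $\mathcal M$. There are finitely many of these, and afterwards all relations in $\mathcal M$ are short. Merge and delete until only relations $a=a^{-1}$ are left in $\mathcal M$, at most one for each letter, and then fold these. The effect on the graph is to collapse to a point each of the finite components spanned by $\mathcal M$.

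Only countably many components of $\Gamma'$ meet $\Sigma$ or contain a one-sided closed path. By Step 2, in any other component every edge outside the middle intervals is a bridge. Such a component is infinite, so it collapses to an infinite tree. By Claim~\ref{claim:folner}, the form $E$ of the final system vanishes at the point corresponding to $\lambda$. This point is generic, so the final system is balanced.
\end{proof}

In the first case the system is tight at $\lambda$ by Lemma~\ref{lem:axial}. In the second it is tight at $\lambda$ by Lemma~\ref{lem:trees}, Corollary~\ref{cor:balanced} and Lemma~\ref{lem:moves}. This completes the proof of Theorem~\ref{thm:tight}.

\section[Connecting Counts to Volumes in ML]{Connecting Counts to Volumes in $\ML$}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A surface $B_i(w)$ with $w$ positive is closed iff $B_i$ misses $\del M$. When $X=\ML_0$, we keep only these $B_i$. In either setting, every surface carried by $B_i$ represents an element of $\F$, so the hypotheses on $M$ force it to have $\chi<0$. The extremal rays of $\overline{Z_i}$ are rational, so $\chi$ is negative on $\overline{Z_i}-\{0\}$. Hence
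\[P_i=\{\lambda\in Z_i^*\mid\chi(\lambda)\ge-1\}\]
is bounded and is a finite union of relatively open rational polytopes. Summing over the charts of dimension $d$, define
\[\mu=\sum_i\kappa_i\,(\phi_i)_*\bigl(\vol|_{Z_i^*}\bigr),\qquad\muor=\sum_i(\phi_i)_*\bigl(2^{-r}\vol|_{Z_i^*}\bigr).\]

For $F\in\F$, Lemma~\ref{lem:pieces} gives a unique pair $(i,g)$ with $g\in Z_i^*\cap\Lambda_i$ and $2F\sim B_i(g)$. The lamination $F/n$ is $\phi_i(g/2n)$. The number of $F\in\F$ with $\chi(F)=-n$ is therefore
\[\sum_i\ \sum_{g\in Z_i^*\cap\Lambda_i,\ \chi(g)=-2n}m(g).\]
By Lemma~\ref{lem:half} and Ehrhart's theorem, this is a quasi-polynomial for $n\ge1$. This proves (1).

As $g$ runs over a coset of $2\Lambda_i$, the point $g/2n$ runs over a translate of $\Lambda_i/n$. If $\dim V_i=d$, this translate has $\vol(P_i)n^d+O(n^{d-1})$ points in $P_i$, and they equidistribute for Lebesgue measure. Charts of lower dimension contribute $O(n^{d-1})$. Summing over the cosets with weight $m$ gives the formula in (2) and weak convergence to $\mu|_P$. The number $\mu(P)=\sum\kappa_i\vol(P_i)$ is rational.

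By Lemma~\ref{lem:pieces} and \eqref{eq:orient}, the orientable $F\in\F$ with $\chi(F)\ge-n$ correspond bijectively to the pairs $(i,w)$ with $w\in nP_i\cap\Lambda_i$ and $\ell(w)=0$. Here $F/n=\phi_i(w/n)$. Corollary~\ref{cor:density} gives the formula in (3) and weak convergence to $\muor|_P$.

The measures $\mu$ and $\muor$ are homogeneous of degree $d$, and on $P$ they are limits of counting measures. So they do not depend on the order of the charts. Given any $d$-dimensional chart, we may list it first, so that $Z_1^*=Z_1$. By Lemma~\ref{lem:disjoint}, the two measures restrict on this chart to $\kappa_1\vol$ and $2^{-r}\vol$. In particular $\mu(P)$ and $\muor(P)$ are positive.

Finally, suppose every $F\in\F$ is orientable. Then the two limits agree, so $\kappa_1=2^{-r}$ almost everywhere on this chart. Since $\kappa_1\ge1\ge2^{-r}$, both equal $1$. This finishes (2), (3) and (4).
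\end{proof}

Our argument gives no rate of convergence in (3). When nonorientable essential surfaces are present, we do not know whether $\muor(P)$ must be rational, or whether the orientable count must be a quasi-polynomial. The conjectures of \cite{DGR} on \emph{connected} surfaces are a separate problem, which we have not addressed; see \cite{L} for recent examples.

\section{Appendix}

The following is a case of \cite[Proposition 6.1]{GLP}. We include a proof in our notation.

\begin{claim}\label{claim:folner}
If all but countably many components of $\Gamma(\lambda)$ are infinite trees, then $E(\lambda)=0$.
\end{claim}
\begin{proof}
Form the double cover of $\Gamma(\lambda)$ with vertices $(x,\sigma)\in D\times\{\pm1\}$, in which an edge with formula $x\mapsto\varepsilon x+f(\lambda)$ joins $(x,\sigma)$ to $(\varepsilon x+f(\lambda),\varepsilon\sigma)$. Along an edge, the real number $\sigma x$ changes by an element of a fixed finite subset of the finitely generated free abelian group $\Pi=\{f(\lambda)\mid f\in\Lambda^*\}$.

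Let $Q\subset\Pi$ be a large cube with respect to a basis. For $y\in\R$, let $T_y$ be the finite subgraph of the cover induced on the vertices with $\sigma x\in y+Q$. For almost every $y$ it is a forest, and each of its components has a vertex with an edge leaving $T_y$. At such a vertex, $\sigma x-y$ is within a bounded distance of the boundary of the cube, and only $o(|Q|)$ elements of $Q$ are.

Now integrate over $y$. The number of vertices of $T_y$ has integral $2|Q|\,|\lambda|$. The number of edges has integral $2|Q|\sum_j|u_j|_\lambda+o(|Q|)$, and the number of components has integral $o(|Q|)$. In a forest the first number is the sum of the other two. Dividing by $2|Q|$ and letting $Q$ grow gives $E(\lambda)=0$.
\end{proof}

\end{document}
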